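# Bi-Lipschitz extension from separated nets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $d\ge2$, every bi-Lipschitz map from a separated net of $\mathbb R^d$ into $\mathbb R^d$ extends to a bi-Lipschitz homeomorphism of $\mathbb R^d$, with a constant depending only on the data. This solves a 2003 problem of Alestalo, Trotsenko and Väisälä, previously solved only in the plane. We also show that every quasi-isometry of $\mathbb R^d$ is at bounded distance from a bi-Lipschitz homeomorphism, and we prove two conjectures of Dymond and Kaluža. After a change of coordinates, the extension is built by Bigot and Gadat's method of matching landmarks with flows.

## 1. Introduction

Throughout, $d\ge 2$. A map $f$ is *$L$-bi-Lipschitz* if $L^{-1}|x-y|\le|f(x)-f(y)|\le L|x-y|$. A set $X\subset\mathbb R^d$ is *$r$-separated* if its distinct points are at distance at least $r$. It is an *$R$-net* if every point of $\mathbb R^d$ is within distance $R$ of a point of $X$. A *separated net* has both properties for some $r,R>0$.

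Alestalo, Trotsenko and Väisälä [ATV, 4.4] asked whether every bi-Lipschitz map from $\mathbb Z^d$, or from any separated net, into $\mathbb R^d$ has a bi-Lipschitz extension to $\mathbb R^d$ with a controlled constant. Navas posed the case of $\mathbb Z^2$ again in [A, Problem 2.6.1].

### Previous results

Dymond and Kaluža [DK1] solved the problem for $d=2$, with a polynomial bound. In [DK2] they showed that, in each dimension, the problems for $\mathbb Z^d$ and for general nets are equivalent. They also reduced both to two conjectures about hyperplanes. The problem and the two conjectures were left open for every $d\ge3$.

A related question was raised by Mitra and Sankaran [MS, Concluding remarks]: is every quasi-isometry of $\mathbb R^d$ at bounded distance from a bi-Lipschitz homeomorphism? They record that this is known on the line.

### New results

**Theorem A.** Let $X\subset\mathbb R^d$ be an $r$-separated $R$-net and let $f:X\to\mathbb R^d$ be $L$-bi-Lipschitz. Then $f$ extends to a $K$-bi-Lipschitz homeomorphism of $\mathbb R^d$, where
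$$K\le C(d,L)\,(R/r)^{4d+4}.$$

Call $f:\mathbb R^d\to\mathbb R^d$ an *$(L,b)$-quasi-isometry*, where $L\geq 1$ and $b>0$, if
$$L^{-1}|x-y|-b\le|f(x)-f(y)|\le L|x-y|+b .$$
Neither continuity nor coarse surjectivity is assumed.

**Theorem B.** There are constants $C_d$, $p_d$ and $\beta(d,L)$ such that, for every $(L,b)$-quasi-isometry $f$ of $\mathbb R^d$, there is a $C_dL^{p_d}$-bi-Lipschitz homeomorphism $g$ of $\mathbb R^d$ with $\sup|f-g|\le\beta(d,L)\,b$.

This answers the question of Mitra and Sankaran. Theorem A implies Conjecture 1.3 of [DK2], as noted there. The next statement is their Conjecture 1.4. Write $P_t=\{x: x_d=t\}$.

**Theorem C.** Let $G:\mathbb R^d\to\mathbb R^d$ be $L$-bi-Lipschitz. Suppose that the map $\psi$, equal to the identity on $P_0$ and to $G$ on $P_1$, is also $L$-bi-Lipschitz. Then $\psi$ extends to a $C(d,L)$-bi-Lipschitz homeomorphism of $\mathbb R^d$.

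The constant $\beta(d,L)$ comes from a compactness argument, so the dependence on $L$ in Theorems A and C is not explicit. We do not decide whether it can be polynomial for $d\ge3$, as it is in the plane.

### Method

Our starting point is the homeomorphic spline of Bigot and Gadat [BG]. To match landmarks $a_i$ to $b_i$ by an invertible map, they move the landmarks along straight segments, fit a vector field to the linear conditions
$$v_t\big((1-t)a_i+tb_i\big)=b_i-a_i\qquad(0\le t\le1),\tag{1}$$
and integrate. Invertibility is then automatic.

In Section 2 we show that this idea gives uniform bounds for infinitely many landmarks, provided their displacements are bounded. A map of a net may have unbounded displacements, but Theorem B supplies coordinates in which they are bounded.

To prove Theorem B, we approximate $f$ on large cubes by bi-Lipschitz homeomorphisms and glue these together. The gluing uses a quantitative form of a theorem of Sullivan, which we prove in Section 4. Beyond standard facts such as invariance of domain and Brouwer degree, the only result we use without proof is the holonomic approximation theorem.

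**Notation.** $B(x,t)$ is the open ball, $B_t=B(0,t)$, and $A^t=\{x:\operatorname{dist}(x,A)<t\}$. The *displacement* of a map $h$ is $\sup|h(x)-x|$. Unless stated otherwise, $C$ denotes constants depending only on $d$.

## 2. Matching infinitely many landmarks by flows

**Lemma 1.** Let $[a_i,b_i]$ be segments of length at most $\ell$, at mutual distances at least $\eta>0$. There is a bounded, smooth, time-independent vector field satisfying (1) whose time-one map is $3(1+5\ell/\eta)^2$-bi-Lipschitz. This map sends each $a_i$ to $b_i$.

*Proof.* Rescale so that $\eta=1$. Fix $i$, and take orthonormal coordinates $(s,u)\in\mathbb R\times\mathbb R^{d-1}$ with $a_i=(0,0)$ and $b_i=(\ell_i,0)$, $\ell_i\geq0$. Choose smooth $5$-Lipschitz functions $\zeta(s)$ and $\chi(u)$ with values in $[0,1]$ such that:

- $\zeta=1$ on $[0,\ell_i]$, and $\zeta=0$ outside $[-\frac14,\ell_i+\frac14]$;
- $\chi(0)=1$, and $\chi(u)=0$ for $|u|\ge\frac14$.

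Put $v_i=(\ell_i\chi(u)\zeta(s)^2,0)$. Its support lies within $\sqrt2/4<1/2$ of the segment. The supports are therefore uniformly separated, and $v=\sum v_i$ satisfies (1).

Let $\sigma_t$ be the flow of $\ell_i\zeta^2$ on $\mathbb R$. The time $\pm1$ maps of $v_i$ are
$$(s,u)\mapsto(\sigma_{\pm\chi(u)}(s),u).$$
Along an orbit with $\zeta>0$ we have $\left|\frac{d}{dt}\frac1{\zeta(\sigma_ts)}\right|=\ell_i|\zeta'(\sigma_ts)|\le5\ell$. Since $\zeta\le1$, it follows for $|t|\le1$ that
$$\partial_s\sigma_t(s)=\frac{\zeta(\sigma_ts)^2}{\zeta(s)^2}\le(1+5\ell)^2 .$$
Where $\zeta(s)=0$, this derivative equals $1$. The $u$-derivative of $\sigma_{\pm\chi(u)}(s)$ has norm at most $5\ell$. So the time-one map of $v$ and its inverse both have derivative bounded by $3(1+5\ell)^2$. ∎

Segments joining arbitrary landmarks may cross. We avoid this by using four legs. A similar routing through parallel levels appears in [DK2].

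**Proposition 2.** Let $(x_i)$ and $(y_i)$ be two $r$-separated families of distinct points, with $|x_i-y_i|\le T$. There is a $C(1+T/r)^{4d+4}$-bi-Lipschitz diffeomorphism $\Phi$ of $\mathbb R^d$ with $\Phi(x_i)=y_i$ for all $i$.

*Proof.* We may assume $r=1$ and $T\ge1$. Call $i\ne j$ *neighbours* if $|x_i-x_j|\le2T+3$. By comparing volumes, each index has at most $n=(4T+7)^d$ neighbours. Put $\eta=1/(10n)$.

Enumerate the indices. Successively choose $x_i'=x_i+\lambda_ie_1$, with $\lambda_i\in[0,\frac14]$, so that the first coordinates of $x_i'$ and $x_j'$ differ by at least $\eta$ for neighbours $i,j$. This is possible because earlier neighbours exclude a set of values $\lambda_i$ of measure at most $2n\eta=\frac15$. In the same way choose $y_i'=y_i+\mu_ie_2$, with $\mu_i\in[0,\frac14]$, so that the second coordinates of neighbours differ by at least $\eta$.

Let $w_i$ have the first coordinate of $x_i'$ and the other coordinates of $y_i'$. Consider the routes
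$$x_i\to x_i'\to w_i\to y_i'\to y_i .$$
The $i$-th route stays within $T+1$ of $x_i$, so routes of non-neighbours are at distance at least $1$.

In the first leg, and in the last, the segments have length at most $\frac14$ and mutual distances at least $\frac12$. The first coordinate is constant along each segment of the second leg, and the second coordinate is constant along each segment of the third. So in each of these two legs the segments have mutual distances at least $\eta$, and length at most $T+1$.

Apply Lemma 1 to each leg and compose. The resulting constant is at most $C(T/\eta)^4\le CT^{4d+4}$. ∎

## 3. Locally bi-Lipschitz maps

A *$K$-immersion* is a map from an open subset of $\mathbb R^d$ to $\mathbb R^d$ that is $K$-bi-Lipschitz on some neighbourhood of each point. By invariance of domain it is a local homeomorphism.

**Lemma 3.**

(a) Let $h$ be a local homeomorphism on a neighbourhood of $\overline B(y,s)$, with $|h(x)-x|<s$ on $\partial B(y,s)$. Then $y$ has exactly one preimage in $B(y,s)$.

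(b) A proper $K$-immersion $\mathbb R^d\to\mathbb R^d$ is a $K$-bi-Lipschitz homeomorphism.

(c) Let $Z$ be a nonempty closed set contained in an open set $\Omega$. Suppose that $H:\Omega\to\mathbb R^d$ is a $K$-immersion on $\Omega\setminus Z$ and that $|H(x)-x|\le\frac1{10}\operatorname{dist}(x,Z)$ on $\Omega$. Then $H$ is a $K$-immersion on $\Omega$.

*Proof.* (a) The straight-line homotopy to the identity shows that the degree at $y$ is $1$. The local degree of a local homeomorphism is $\pm1$ and is locally constant, hence constant on the ball. So there is exactly one preimage.

(b) A proper local homeomorphism of $\mathbb R^d$ is a covering map, hence a homeomorphism. It and its inverse are locally, hence globally, $K$-Lipschitz.

(c) Let $z\in Z$ and $B(z,2t)\subset\Omega$. Take $y\in B(z,t)$ and put $s=\operatorname{dist}(y,Z)$. If $H(x)=y$, then $|x-y|\le(s+|x-y|)/10$, so $|x-y|\le s/9$. If $s=0$, the only preimage of $y$ is $y$. If $s>0$, part (a) applied to $B(y,s/2)$ shows that there is exactly one preimage.

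Thus $H^{-1}$ is defined on $B(z,t)$. On this ball both $H$ and $H^{-1}$ are continuous, fix the points of $Z$, and are locally $K$-Lipschitz off $Z$. Cutting a segment at its first and last points in $Z$ shows that both are $K$-Lipschitz on the ball. Hence $H$ is $K$-bi-Lipschitz on $B(z,t/2)$. ∎

The next lemma is a quantitative Schoenflies statement. It is proved by infinite repetition, an idea going back to Mazur [M].

**Lemma 4 (filling a hole).** Let $h$ be a $K$-immersion of $\{1<|x|<12\}$ with displacement at most $\delta_0=1/200$. There is a $CK^7$-immersion $H:B_{10}\to B_{11}$ that agrees with $h$ on $\{4.5<|x|<10\}$.

*Proof.* By Lemma 3(a), $h^{-1}$ is a well-defined $K$-immersion on $\{2<|y|<11\}$, with displacement at most $\delta_0$.

Let $\sigma$ be the radial homeomorphism whose profile is $t$ on $[0,3]$, is $t/2$ on $[8,\infty)$, and is affine in between. It is $1$-Lipschitz and its inverse is $5$-Lipschitz. Put $\tau=\frac12\sigma^{-1}$. Then $\tau(y)=y/2$ for $|y|\le3$, and $\tau(y)=y$ for $|y|\ge4$.

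Define $\Lambda$ on $B_{11}$ by
$$\Lambda(y)=y/2\quad\text{for }|y|<2.5,\qquad \Lambda(y)=\tau h\sigma h^{-1}(y)\quad\text{for }2<|y|<11 .$$
The two formulas agree on the overlap. So $\Lambda$ is a $CK^2$-immersion, and
$$|\Lambda(y)-y/2|\le5\delta_0,\qquad \Lambda(h(x))=h(x/2)\quad\text{for }9<|x|<10.\tag{2}$$

Thus $\Lambda$ maps $B_{11}$ into itself, and $|\Lambda^k(y)-2^{-k}y|\le10\delta_0$. In particular $\Lambda^3(B_{11})\subset B_2$, so $2^k\Lambda^k=8\Lambda^3$ for $k\ge3$. Hence, for every $k\ge0$, the map $2^k\Lambda^k$ is a $CK^6$-immersion with displacement at most $80\delta_0$.

Set $H(0)=0$ and
$$H(x)=\Lambda^k\big(h(2^kx)\big)\qquad\text{when }4.5<|2^kx|<10,\quad k\ge0 .$$
By (2) these definitions agree on overlaps. They give a $CK^7$-immersion on $B_{10}\setminus\{0\}$, with $|H(x)-x|\le81\delta_02^{-k}\le|x|/10$. Lemma 3(c) with $Z=\{0\}$ completes the proof. ∎

## 4. Cutting off a map close to the identity

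**Proposition 5.** There is $c=c(d)\ge1$ with the following property. Let $A\subset\mathbb R^d$ be nonempty, let $\delta>0$, and let $h$ be a $K$-immersion of $A^{c\delta}$ with displacement at most $\delta$. Then there is a $cK^7$-bi-Lipschitz homeomorphism $H$ of $\mathbb R^d$, with displacement at most $c\delta$, that equals $h$ on $A$ and the identity outside $A^{c\delta}$.

Results of this type are due to Sullivan [S]; see also [TV1, L]. They adapt the immersion trick of Kirby and Edwards [K, EK], and they rely on the deep existence theorem for almost parallelizable closed hyperbolic manifolds. We follow the same outline: pull $h$ back by an immersion, then fill the holes. In place of the hyperbolic manifold we use a map $\alpha$ that interpolates linearly between rescaled copies of one periodic map.

### Step 1. A periodic map

We use the following case of the holonomic approximation theorem of Eliashberg and Mishachev [EM, Theorem 1.2.1].

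> Let $\Sigma$ be a subcomplex of positive codimension in a smooth triangulation of a closed manifold $Y$. Let $\mathcal F$ be a section of the jet bundle $J^1(Y,\mathbb R^q)$, and let $\varepsilon>0$. There are a diffeomorphism $\Theta$ of $Y$ and a smooth map from a neighbourhood of $\Theta(\Sigma)$ to $\mathbb R^q$ whose $1$-jet is $\varepsilon$-close to $\mathcal F$ on that neighbourhood.

For a square matrix $S$, write $S\succeq\lambda$ if $\langle S\xi,\xi\rangle\ge\lambda|\xi|^2$ for all $\xi$.

**Lemma 6.** There are a smooth $\mathbb Z^d$-periodic map $\pi:\mathbb R^d\to\mathbb R^d$ and a smooth embedding $\iota:\mathbb R^d\to\mathbb R^d$ such that the sets $\iota(\mathbb R^d)+m$, $m\in\mathbb Z^d$, are pairwise disjoint, and
$$D\pi(x)\succeq\tfrac12\qquad\text{for }x\notin\iota(B_1)+\mathbb Z^d.$$

*Proof.* Let $Y=\mathbb R^d/\mathbb Z^d$, and let $\Sigma$ be the image of the boundary of the unit cube. Apply the theorem to the section with value $0$ and derivative $I$ at every point. After multiplying by a cutoff function, we obtain a smooth $\pi:Y\to\mathbb R^d$ with $\|D\pi-I\|\le\frac12$ on an open neighbourhood $U$ of $\Theta(\Sigma)$.

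The compact set $Y\setminus U$ lies in $Y\setminus\Theta(\Sigma)$, which is diffeomorphic to $\mathbb R^d$. Choose a diffeomorphism $\mathbb R^d\to Y\setminus\Theta(\Sigma)$ under which the image of $B_1$ contains $Y\setminus U$, and let $\iota$ be a lift of it. ∎

Fix $\Delta\ge\max(1,\operatorname{diam}\iota(B_{14}))$ and put $M=10\Delta$. Fix $\gamma\in(0,1)$ smaller than the distance from $\iota(B_t)$ to the complement of $\iota(B_{t+1})$ for $t=12,13$. Let $N>\max(5,\Delta/\gamma)$ be a large number, chosen in Step 3, and put $s_k=N^{-k}$. The constants $C_1,C_2$ below depend only on $d$, and not on $N$ or $A$.

For $k\geq0$, a *$k$-cell* $Q$ is given by a chart $\iota_Q=s_k(\iota+m)$ with $m\in\mathbb Z^d$. Write $Q(t)=\iota_Q(B_t)$.

### Step 2. The map $\alpha$ and the holes

Put
$$\rho(x)=5M-\operatorname{dist}(x,A),\qquad W=\{\rho>0\}=A^{5M}.$$
The function $\rho$ is $1$-Lipschitz. For each $k\ge1$ there is a smooth $\phi_k:\mathbb R^d\to[0,1]$ such that:

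1. $\phi_k=0$ where $\rho\ge4Ms_{k-1}$, and $\phi_k=1$ where $\rho\le3Ms_{k-1}$;
2. for every $(k-1)$-cell $Q$, either $\phi_k\equiv0$ or $\phi_k\equiv1$ on $Q(13)$;
3. $\|D^j\phi_k\|\le C_1N^{j(k-1)}$ for $j=1,2$.

To construct it, let $E$ be the union of $\{\rho\le3.5Ms_{k-1}\}$ with all the sets $Q(14)$ of level $k-1$ that meet it. Every $Q(14)$ of that level is contained in $E$ or disjoint from $E$. Mollify the indicator function of $E$ at radius $\gamma s_{k-1}$. Property 1 holds because $\Delta+1<M/2$, and property 2 holds by the choice of $\gamma$.

Note that $\phi_{k+1}(x)>0$ implies $\phi_k(x)=1$.

Next, mollify the indicator function of $\{\rho\le1.5Ms_k\}$ at radius $s_k$. This gives a smooth $\omega_k:\mathbb R^d\to[0,1]$ that equals $0$ where $\rho\ge2Ms_k$ and $1$ where $\rho\le Ms_k$, with $\|D^j\omega_k\|\le C_1N^{jk}$ for $j=1,2$.

Put $\theta_k=\phi_k^2-\omega_k$. Then $0\le\theta_k\le\phi_k^2$, and
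$$\operatorname{supp}\theta_k\subset\{Ms_k\le\rho\le4Ms_{k-1}\},\qquad \theta_k=1\ \text{ where }\ 2Ms_k\le\rho\le3Ms_{k-1}.\tag{3}$$
Only consecutive supports can meet. On $W$ define
$$\alpha(x)=x+\sum_{k\ge1}\alpha_k(x),\qquad \alpha_k(x)=\theta_k(x)\,\pi(N^kx).$$
The sum is locally finite, and $\alpha$ is the identity where $\rho\ge4M$. Choose $C_2\ge2C_1\sup|\pi|$ so that
$$\|D^j\alpha_k\|\le C_2N^{jk}\qquad(j=0,1,2).\tag{4}$$

Call a $k$-cell $Q$, with $k\ge1$, *active* if $\phi_{k+1}\equiv0$ and $\phi_k\not\equiv0$ on $Q(13)$. For such a cell, property 1 gives
$$3Ms_k<\rho<5Ms_{k-1}\quad\text{on }Q(13).\tag{5}$$
So these sets lie in $W\setminus A$ and form a locally finite family in $W$.

*The sets $Q(12)$, for $Q$ active, are pairwise disjoint.* This is clear within one level. Suppose $Q$ and $Q'$ are active, of levels $k<l$. Some $x\in Q'(13)$ has $\phi_l(x)>0$, hence $\phi_{k+1}(x)>0$. So $x\notin Q(13)$, and
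$$\operatorname{dist}(x,Q(12))\ge\gamma s_k>\Delta s_l\ge\operatorname{diam}Q'(13).$$

Let $V$ be the open set obtained from $W$ by removing $\overline{Q(1)}$ for every active $Q$.

### Step 3. The derivative of $\alpha$

Fix $N$, depending only on $d$, so that also $N\ge\max(4C_2+1,\,2C_2^2)$. We claim that
$$D\alpha(x)\succeq\frac1{N\rho(x)}\qquad(x\in V).\tag{6}$$

If $\theta_j(x)=0$, then $D\alpha_j(x)=0$, because $\theta_j\ge0$. So if all the $\phi_k$ vanish at $x$, then $D\alpha(x)=I$ and $\rho(x)>3M$, and (6) holds.

Otherwise let $k$ be the largest index with $\phi:=\phi_k(x)>0$. Then $3Ms_k<\rho(x)<4Ms_{k-1}$. With the convention $\alpha_0=0$,
$$D\alpha(x)=I+D\alpha_{k-1}(x)+D\alpha_k(x).$$
If $x$ lay in $Q(1)$ for a $k$-cell $Q$, that cell would be active by property 2, contrary to $x\in V$. Hence $D\pi(N^kx)\succeq\frac12$. Since $\theta_k=\phi_k^2$ near $x$,
$$D\alpha_k(x)\succeq\tfrac12\phi^2N^k-C_2\phi N^{k-1}.\tag{7}$$

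*Case $\phi=1$.* By (4) and (7),
$$D\alpha(x)\succeq\tfrac12N^k-2C_2N^{k-1}\ge\tfrac14N^{k-1}.$$

*Case $0<\phi<1$.* Then $3Ms_{k-1}<\rho(x)<4Ms_{k-1}$. By property 2, $x$ lies in no set $Q(13)$ of level $k-1$. If $k\ge2$, then $\theta_{k-1}=1$ near $x$ by (3), so Lemma 6 gives
$$I+D\alpha_{k-1}(x)\succeq\tfrac12N^{k-1}.$$
This also holds for $k=1$. Minimizing over $\phi$ shows that the right side of (7) is at least $-\frac12C_2^2N^{k-2}\ge-\frac14N^{k-1}$. So again $D\alpha(x)\succeq\frac14N^{k-1}$.

Since $N^k>3M/\rho(x)$, this proves (6).

From now on $C$ may depend on $N$. By (3) and (4), on all of $W$,
$$|\alpha(x)-x|\le C,\qquad\|D\alpha\|\le C/\rho,\qquad\|D^2\alpha\|\le C/\rho^2.\tag{8}$$

By (6) and (8), there is $a=a(d)\in(0,\frac1{10})$ such that, for every $x\in V$, we have $D\alpha\succeq1/(2N\rho(x))$ throughout the ball $U_x=B(x,a\rho(x))\subset W$. Integrating along segments gives the first assertion below, and the second follows because $\alpha$ is open on $U_x$:
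$$\rho(x)\,\alpha\ \text{ is $C$-bi-Lipschitz on }U_x,\qquad \alpha(U_x)\supset B(\alpha(x),a/C).\tag{9}$$

### Step 4. Pulling back and filling

Proposition 5 is invariant under rescaling. It therefore suffices to prove it for one small value $\delta=\delta(d)$, chosen below. We then take $c$ large enough that $W\cup\alpha(W)\subset A^{c\delta}$, which (8) permits, and large enough for the final bounds.

For $\delta$ small and $x\in V$, (9) gives a unique point $\tilde h(x)\in U_x$ with
$$\alpha(\tilde h(x))=h(\alpha(x)),$$
and
$$|\tilde h(x)-x|\le C\delta\rho(x)\le a\rho(x)/2.\tag{10}$$
By (10), $\tilde h(u)\in U_x$ for all $u$ near $x$. Thus $\tilde h=(\alpha|_{U_x})^{-1}\circ h\circ\alpha$ near $x$. The scale factors in (9) cancel, so $\tilde h$ is a $CK$-immersion on $V$. If $x\in A$, then $\alpha$ is the identity on $U_x$, so $\tilde h(x)=h(x)$.

Let $Q$ be an active $k$-cell. The annulus $Q(12)\setminus\overline{Q(1)}$ lies in $V$. By (5) and (10), $\tilde h$ moves its points by at most $C\delta s_k$. For $\delta$ small, it therefore maps the annulus into $Q(13)$. Since $\iota$ is bi-Lipschitz on $B_{13}$, the map $\iota_Q^{-1}\tilde h\,\iota_Q$ is a $CK$-immersion of $\{1<|x|<12\}$ with displacement at most $C\delta$. Fix $\delta$ so that this is also at most $\delta_0$. Lemma 4 then gives a filling $H_Q:B_{10}\to B_{11}$.

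Define
$$H=\begin{cases}\iota_QH_Q\iota_Q^{-1}&\text{on }Q(10),\ Q\text{ active},\\ \tilde h&\text{on }W\setminus\bigcup_{Q\text{ active}}\overline{Q(5)},\\ \mathrm{id}&\text{on }Z=\mathbb R^d\setminus W.\end{cases}$$
The definitions agree on overlaps. The map $H$ is a $CK^7$-immersion on $W$, and $H=h$ on $A$.

On $W$ we have $|H(x)-x|\le\rho(x)/10$. Where $H=\tilde h$, this follows from (10). On $Q(10)$ it follows from $|H(x)-x|\le\Delta s_k$ and (5).

If $Z$ is nonempty, then $\rho(x)\le\operatorname{dist}(x,Z)$, and Lemma 3(c) applies. So in all cases $H$ is a $CK^7$-immersion on $\mathbb R^d$. Its displacement is at most $M/2$, so it is proper. Lemma 3(b) completes the proof of Proposition 5. ∎

## 5. Proof of Theorem B

**Lemma 7.** For all $L\ge1$ and $\varepsilon>0$ there is $b_0=b_0(d,L,\varepsilon)>0$ with the following property. For every $(L,b_0)$-quasi-isometry $f$ and every $z\in\mathbb R^d$, there is an $L$-bi-Lipschitz homeomorphism $g_z$ of $\mathbb R^d$ with $|f-g_z|\le\varepsilon$ on $z+[-1,1]^d$.

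*Proof.* Otherwise, after translations, there are $(L,1/n)$-quasi-isometries $f_n$ with $f_n(0)=0$ for which the conclusion fails at $z=0$. A subsequence converges at every rational point. The limit is $L$-bi-Lipschitz, so it extends to an $L$-bi-Lipschitz map $g$ of $\mathbb R^d$. By Lemma 3(b), $g$ is a homeomorphism.

The inequality $|f_n(x)-f_n(q)|\le L|x-q|+1/n$, applied with $q$ in a fine finite set of rational points, shows that the convergence is uniform on $[-1,1]^d$. This is a contradiction. ∎

We glue these local approximations in $m=2^d$ rounds. Gluing in boundedly many rounds is a device used, for example, in [TV2].

Let $c$ be the constant of Proposition 5. Put
$$t_j=2^{-j},\qquad\varepsilon_j=(3cL^2)^{j-1}\varepsilon,\qquad K_1=L,\qquad K_{j+1}=cL^8K_j^7,$$
where $\varepsilon>0$ is chosen so that $2cL\varepsilon_m\le t_m$. Take $b_0$ from Lemma 7, and first suppose that $f$ is an $(L,b_0)$-quasi-isometry.

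Colour the cubes $I_z=z+[-\frac12,\frac12]^d$, $z\in\mathbb Z^d$, with colours $1,\dots,m$ according to $z$ modulo $2$. Cubes of the same colour have disjoint open $\frac12$-neighbourhoods. Let $S_j$ be the union of the cubes of colour at most $j$.

**Claim.** For each $j\le m$ there is a $K_j$-immersion $F_j$ of $S_j^{t_j}$ with $|F_j-f|\le\varepsilon_j$.

For $j=1$, let $F_1=g_z$ on $I_z^{1/2}$ for each cube of colour $1$.

Suppose $F_j$ has been constructed, with $j<m$, and write $t=t_{j+1}=t_j/2$. For each cube $I_z$ of colour $j+1$, let
$$A_z=S_j^{t}\cap I_z^{t}.$$
If $A_z$ is empty, put $H_z=\mathrm{id}$. Otherwise $A_z^t\subset S_j^{t_j}\cap I_z^{1/2}$. On this set $g_z^{-1}F_j$ is an $LK_j$-immersion with displacement at most
$$L(\varepsilon_j+\varepsilon)\le2L\varepsilon_j=:\delta .$$
Since $c\delta\le t$, Proposition 5 gives a $c(LK_j)^7$-bi-Lipschitz homeomorphism $H_z$ that equals $g_z^{-1}F_j$ on $A_z$ and has displacement at most $c\delta$.

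Define $F_{j+1}=F_j$ on $S_j^t$, and $F_{j+1}=g_zH_z$ on $I_z^t$ for each cube of colour $j+1$. The only overlaps of these open sets are the sets $A_z$, where the definitions agree. So $F_{j+1}$ is a $K_{j+1}$-immersion of $S_{j+1}^t$. On $I_z^t$,
$$|F_{j+1}-f|\le Lc\delta+\varepsilon\le\varepsilon_{j+1}.$$
This proves the claim.

The map $F_m$ is defined on all of $\mathbb R^d$ and is within $\varepsilon_m\le1$ of $f$. It is therefore proper. By Lemma 3(b) it is a $K_m$-bi-Lipschitz homeomorphism, and the recursion gives $K_m\le C_dL^{p_d}$.

For general $b$, apply this to $x\mapsto\lambda f(x/\lambda)$ with $\lambda=b_0/b$, and scale back. This proves Theorem B with $\beta=1/b_0$. ∎

## 6. Proof of Theorem A

For each $x\in\mathbb R^d$ choose a nearest point $\nu(x)\in X$. Then $f\circ\nu$ is an $(L,2LR)$-quasi-isometry that extends $f$. Put $K_0=C_dL^{p_d}$. Theorem B gives a $K_0$-bi-Lipschitz homeomorphism $g$ with $|g-f|\le2\beta LR$ on $X$.

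For $x\in X$, put $y_x=g^{-1}(f(x))$. The families $(x)_{x\in X}$ and $(y_x)_{x\in X}$ are both $r/(K_0L)$-separated, and
$$|y_x-x|\le2\beta K_0LR .$$
Proposition 2 gives a diffeomorphism $\Phi$ with $\Phi(x)=y_x$ for all $x\in X$. Then $g\circ\Phi$ extends $f$, and its bi-Lipschitz constant is at most
$$CK_0\big(1+2\beta K_0^2L^2R/r\big)^{4d+4}.$$
Since $R\ge r/2$ for any $r$-separated $R$-net, this has the required form. ∎

In particular, every bi-Lipschitz bijection between two separated nets of $\mathbb R^d$ is the restriction of a bi-Lipschitz homeomorphism of $\mathbb R^d$.

## 7. Proof of Theorem C

In this section all constants depend only on $d$ and $L$. By Lemma 3(b), $G$ is a homeomorphism.

**Normalization.** The connected set $G(P_1)$ is at distance at least $1/L$ from $P_0$. After composing $G$ and $\psi$ with the reflection in $P_0$ if necessary, we may assume $G(P_1)\subset\{x_d\ge1/L\}$.

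The half-space $\{x_d<1/L\}$ then lies in the image of one side of $P_1$. Precomposing $G$ with the reflection in $P_1$ does not change $\psi$, so we may assume
$$G(\{x_d\ge1\})\subset\{x_d\ge1/L\}.\tag{11}$$
For $p\in P_1$, comparing $\psi(p)$ with $\psi(p-e_d)$ gives $|G(p)-p|\le L+1$.

**A quasi-isometry.** Let $f=G$ on $\{x_d\ge1\}$ and $f=\mathrm{id}$ elsewhere. We check that $f$ is an $(L,L+3)$-quasi-isometry. It suffices to consider points $x,y$ with $x_d<1\le y_d$.

The upper bound follows by cutting $[x,y]$ where it meets $P_1$. For the lower bound, put $x'=x-e_d$. By (11), the segment $[x',G(y)]$ contains a point $G(p)$ with $p\in P_1$. Hence
$$|x'-G(y)|\ge|x'-p|-(L+1)+\frac{|p-y|}L\ge\frac{|x'-y|}L-(L+1).$$
Replacing $x'$ by $x$ costs at most $2$.

**Extension from distant half-spaces.** Let $g$ be the homeomorphism that Theorem B gives for $f$. On $\{|x_d|>1\}$, the map $g^{-1}f$ is an immersion with controlled constant and with displacement at most some $\delta=\delta(d,L)>0$. Put $T=1+c\delta$, and apply Proposition 5 with $A=\{|x_d|\ge T\}$ to obtain $H$. Then $F=gH$ is bi-Lipschitz with controlled constant. It is the identity on $P_{-T}$ and equals $G$ on $P_T$.

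**Moving the hyperplanes back.** Put $\eta=1/(3L^2)$. By (11),
$$G(\{x_d\ge1-\eta\})\subset\{x_d\ge 2/(3L)\}\subset\{x_d>\eta\}.\tag{12}$$
Choose piecewise linear homeomorphisms $\sigma,\tau_0,\tau_1$, with controlled constants and changing only the last coordinate, such that:

- $\sigma(P_0)=P_{-T}$ and $\sigma(P_1)=P_T$;
- $\tau_0(P_{-T})=P_0$, and $\tau_0$ is the identity on $\{x_d\ge\eta\}$;
- $\tau_1(P_T)=P_1$, and $\tau_1$ is the identity on $\{x_d\le1-\eta\}$.

By (12), $\tau_0$ fixes $G(P_T)$ pointwise and $G\tau_1G^{-1}$ fixes $P_0$ pointwise. Therefore
$$\Psi=(G\tau_1G^{-1})\circ\tau_0\circ F\circ\sigma$$
is the identity on $P_0$ and equals $G$ on $P_1$. It is the required extension. ∎

## References

[A] F. Adiceam et al., *Open problems and conjectures related to the theory of mathematical quasicrystals*, Arnold Math. J. 2 (2016), 579–592.

[ATV] P. Alestalo, D. A. Trotsenko, J. Väisälä, *Linear bilipschitz extension property*, Siberian Math. J. 44 (2003), 959–968.

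[BG] J. Bigot, S. Gadat, *Smoothing under diffeomorphic constraints with homeomorphic splines*, arXiv:math/0611417.

[DK1] M. Dymond, V. Kaluža, *Planar bilipschitz extension from separated nets*, J. London Math. Soc. 113 (2026), no. 4; arXiv:2410.22294.

[DK2] M. Dymond, V. Kaluža, *Extending bilipschitz mappings between separated nets*, Ann. Fenn. Math. 51 (2026), 237–260; arXiv:2507.22007.

[EK] R. D. Edwards, R. C. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971), 63–88.

[EM] Y. Eliashberg, N. Mishachev, *Holonomic approximation and Gromov's h-principle*, arXiv:math/0101196. See also their *Introduction to the h-Principle*, AMS, 2002, Chapter 3.

[K] R. C. Kirby, *Stable homeomorphisms and the annulus conjecture*, Ann. of Math. 89 (1969), 575–582.

[L] J. Luukkainen, *Respectful deformation of bi-Lipschitz and quasisymmetric embeddings*, Ann. Acad. Sci. Fenn. Ser. A I Math. 13 (1988), 137–177.

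[M] B. Mazur, *On embeddings of spheres*, Bull. Amer. Math. Soc. 65 (1959), 59–65.

[MS] O. Mitra, P. Sankaran, *Embedding certain diffeomorphism groups in the quasi-isometry groups of Euclidean spaces*, arXiv:1809.00816.

[S] D. Sullivan, *Hyperbolic geometry and homeomorphisms*, in Geometric Topology, Academic Press, 1979, 543–555.

[TV1] P. Tukia, J. Väisälä, *Lipschitz and quasiconformal approximation and extension*, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981), 303–342.

[TV2] P. Tukia, J. Väisälä, *Quasiconformal extension from dimension $n$ to $n+1$*, Ann. of Math. 115 (1982), 331–348.
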